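# Non-vanishing of cyclotomic twists for cusp forms on noncongruence subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract**

We extend Rohrlich's non-vanishing theorem, for twists of $p$-power conductor, to every critical value of every cusp form on a subgroup of finite index of $SL_2(\mathbb Z)$. The main step is a linear independence statement for modular symbols of denominator $p^n$, proved without Hecke operators.

## 1 Introduction

Rohrlich proved that if $f$ is a newform of weight two and $p$ is a prime, then $L(f,\chi,1)\neq0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor ([Rohrlich 84], [Rohrlich 88]). His proof averages the approximate functional equation over the Galois conjugates of $\chi$. Kim and Sun studied the corresponding question in homology: on a congruence modular curve, what is spanned by the symbols $\{\infty,\eta a/p^n\}$, taken jointly over the roots of unity $\eta\in\mathbb Z_p^\times$ up to sign ([Kim–Sun])?

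On a noncongruence subgroup this method breaks down. There is no Euler product, and no functional equation of the usual kind for $L(f,\chi,s)$. Each additive twist has a functional equation, but the dual form depends on the cusp that $a/p^n$ defines on the curve. The joint distribution of the cusps $\eta a/p^n$ is unknown even for abelian covers of congruence curves, where it is the subject of conjectures of He and Yan ([He–Yan 26], Conjectures 1.1 and 1.2).

We show that the non-vanishing theorem nevertheless holds for every subgroup of finite index, in every weight $k\ge 2$ and at every critical point (Corollary 5). We also prove the homological statement, with rational coefficients, on all these curves (Corollary 6). At the central point, the idea is to force one geodesic to follow a closed orbit for a while, and to bound everything else on all sheets of the cover at once. We then never need to know at which cusp a geodesic ends.

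## 2 Outline of the proof

Fix a prime $p$ and integers $k\geq2$ and $1\le j\le k-1$. Write $e(z)=e^{2\pi iz}$ and $q=p^n$. By a *cusp form* we mean a holomorphic cusp form of weight $k$ for some subgroup of finite index of $SL_2(\mathbb Z)$. Cusp forms constitute a vector space, stable under the action of $GL_2^+(\mathbb Q)$ and under $g(z)\mapsto\overline{g(-\bar z)}$.

Let $f=\sum_{\nu\ge1}c_\nu e(\nu z/w)$ be a cusp form, where $w$ is a positive integer, and put $L(f,\chi,s)=\sum c_\nu\chi(\nu)\nu^{-s}$. Replacing $f(z)$ by $f(wz)$, we assume $w=1$. For a cusp form $g$ and $x\in\mathbb Q$, put
$$P_g(x)=P_{g,j}(x)=\int_0^\infty g(x+iy)\,y^{j-1}\,dy .$$
If $\chi$ is primitive modulo $q$, the Mellin transform continues $L(f,\chi,s)$ to an entire function, and
$$\frac{(j-1)!}{(2\pi)^j}\Big(\sum_{a\bmod q}\bar\chi(a)e(a/q)\Big)L(f,\chi,j)=\sum_{a\bmod q}\bar\chi(a)P_f(a/q).\tag{1}$$

**Lemma 1** *There is a number field $K$ such that $L(f,\chi,j)=0$ implies $L(f,\chi^\sigma,j)=0$ for all $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/K)$.*

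**Proof** We have $P_f(x)=i^{-j}\int_x^{i\infty}f(z)(z-x)^{j-1}dz$. As in [Manin 72], cut the path into paths $\{\gamma0,\gamma\infty\}$ with $\gamma\in SL_2(\mathbb Z)$. This writes $P_f(x)$ as a rational combination of the finitely many numbers
$$i^{-j}\int_0^{i\infty}(f|_k\gamma)(z)\,z^l\,dz,\qquad 0\le l\le k-2 .$$
Choose a basis of their $\overline{\mathbb Q}$-span. The coordinates of all the $P_f(x)$ in this basis lie in one number field $K$. If the right side of (1) vanishes, so does each of its coordinates, and we apply $\sigma$ to these. $\square$

Let $\Delta$ be the torsion subgroup of $\mathbb Z_p^\times$. For $b\in\mathbb Z_p$, we regard $b/q$ as an element of $\mathbb Q/\mathbb Z$. Consider the following data:

- a power $m>1$ of $p$, and an integer $a_0$ prime to $p$;
- cusp forms $g_1,\dots,g_r$ of period 1, with $g_1\ne0$;
- units $b_1=1,b_2,\dots,b_r$ of $\mathbb Z_p$, with $b_2,\dots,b_r$ algebraic and irrational.

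To these we attach the sums
$$\Sigma_n(a)=\sum_{i=1}^r\operatorname{Re}P_{g_i}(b_ia/p^n),\qquad a\equiv a_0\pmod m .$$
The next step is the usual Galois averaging (compare [Washington 78] and [He–Yan 26], §1.5.2).

**Proposition 2** *Suppose that $c_{\nu_0}\neq0$ for some $\nu_0$ prime to $p$, and that $L(f,\chi,j)=0$ for infinitely many primitive $\chi$ of $p$-power conductor. Then there are data as above such that $\Sigma_n$ vanishes identically for infinitely many $n$.*

**Proof** We have $\mathbb Z_p^\times=\Delta\times U$ with $U=1+2p\mathbb Z_p$. Enlarge $K$ so that it contains the values of all characters of $\Delta$. Choose $m$ such that the image of $\mathrm{Gal}(\overline{\mathbb Q}/K)$ under the $p$-adic cyclotomic character contains $1+m\mathbb Z_p$.

Let $\chi$ have large conductor $q$, with $L(f,\chi,j)=0$, and let $\chi_1$ be its component on $U$. By Lemma 1, the sum (1) vanishes for all the characters $\chi\chi_1^{ml}$, $l\in\mathbb Z$. The kernel of $\chi_1^m$ in $(\mathbb Z/q\mathbb Z)^\times$ consists of the elements $\eta(1+tq/m)$, with $\eta\in\Delta$ and $t$ modulo $m$. Moreover $\chi(1+tq/m)=e(ut/m)$ for some $u$, which is prime to $p$ because $\chi$ is primitive. Orthogonality gives, for every unit $a$,
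$$\sum_{\eta\in\Delta}\bar\chi(\eta)\sum_{t\bmod m}e(-ut/m)\,P_f\Big(\frac{\eta a}{q}+\frac{\eta at}{m}\Big)=0 .$$
Along an infinite subsequence, $u \bmod m$ and $\chi|_\Delta$ are constant. Take $a_0\equiv u\nu_0^{-1}\pmod m$. For $a\equiv a_0$, the relation becomes
$$\sum_{\eta\in\Delta}P_{f_\eta}(\eta a/q)=0,\qquad f_\eta(z)=\bar\chi(\eta)\sum_{\nu\eta\equiv\nu_0\ (m)}c_\nu e(\nu z).$$
Each $f_\eta$ is a combination of rational translates of $f$, hence a cusp form, and $f_1\neq0$.

Put $h_\eta(z)=\overline{f_{-\eta}(-\bar z)}$, so that $P_{f_{-\eta}}(-x)=\overline{P_{h_\eta}(x)}$. Let $b_1=1,\dots,b_r$ represent $\Delta/\{\pm1\}$. The real part of the relation says that $\Sigma_n=0$ for the forms $f_{b_i}+h_{b_i}$. The imaginary part says the same for the forms $\sqrt{-1}\,(f_{b_i}-h_{b_i})$. In at least one of these two families, the first form is non-zero. $\square$

It remains to show that $\Sigma_n$ cannot vanish identically. For any data as above, we prove:

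**Proposition 3** *If $j\ne k/2$, then for all large $n$ there is $a\equiv a_0\pmod m$ with $\Sigma_n(a)\neq0$.*

**Proposition 4** *If $j=k/2$, there are $\kappa\ne0$ and $\varepsilon_0>0$ with the following property. For every $\varepsilon\in(0,\varepsilon_0]$, there are integers $a_n\equiv a_0\pmod m$ such that*
$$\Sigma_n(a_n)=(\kappa\varepsilon+o(1))\log p^n\qquad(n\to\infty).$$

Together with Proposition 2, these give our main result.

**Corollary 5** *Let $f=\sum c_\nu e(\nu z/w)$ be a cusp form of weight $k\ge2$ for any subgroup of finite index of $SL_2(\mathbb Z)$. Let $p$ be a prime such that $c_\nu\neq0$ for some $\nu$ prime to $p$. Then, for all but finitely many primitive characters $\chi$ of $p$-power conductor,*
$$L(f,\chi,j)\ne0\qquad\text{for } j=1,\dots,k-1 .$$

**Corollary 6** *Let $\Gamma\subset SL_2(\mathbb Z)$ have finite index and contain the translation by 1, and let $X_\Gamma$ be the associated compact curve. Let $\alpha_1,\dots,\alpha_r\in\mathbb Z_p^\times$ have algebraic irrational ratios $\alpha_i/\alpha_l$ for $i\ne l$. For all large $n$, the subspace of $H_1(X_\Gamma,\mathrm{cusps};\mathbb Q)^r$ spanned by the tuples*
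$$\big(\{\infty,\alpha_1a/p^n\},\dots,\{\infty,\alpha_ra/p^n\}\big),\qquad a\equiv a_0\pmod m,$$
*contains $H_1(X_\Gamma;\mathbb Q)^r$.*

**Proof** Take $k=2$ and $j=1$. A real linear form on the relative homology sends $\{\infty,x\}$ to $\operatorname{Re}P_g(x)+\beta(x)$, where $g\in S_2(\Gamma)$ and $\beta(x)$ depends only on the cusp $\Gamma x$. It vanishes on the absolute homology exactly when $g=0$.

Suppose that the conclusion fails for infinitely many $n$. For each of them there are forms $g_i^{(n)}$, not all zero, such that $\sum_i\operatorname{Re}P_{g_i^{(n)}}(\alpha_ia/q)$ takes at most $C^r$ values, where $C$ is the number of cusps. After scaling, extracting a subsequence and renumbering, we may assume $g_i^{(n)}\to g_i$ with $g_1\ne0$.

By the bound (3) below, replacing $g_i^{(n)}$ by $g_i$ changes the sum by $o(\log q)$, uniformly in $a$. Apply Proposition 4 in the variable $\alpha_1a$, with $b_i=\alpha_i/\alpha_1$ and with $C^r+1$ different values of $\varepsilon$. For large $n$ this produces $C^r+1$ distinct values, a contradiction. $\square$

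**Remarks** The hypothesis on $p$ in Corollary 5 is necessary, since otherwise all the non-trivial twists vanish identically. No algebraicity of the $c_\nu$ is assumed. A fixed auxiliary twist can be absorbed into $f$.

These results are in characteristic zero. They do not prove the conjectures of He and Yan, or non-vanishing modulo a fixed prime. Only one prime is allowed unbounded ramification here, whereas for newforms Rohrlich allows finitely many.

## 3 Proof of Proposition 3

We pass to a limit in a real torus, in the spirit of [Ferrero–Washington 79].

Let $g\neq0$ be a cusp form and let $l>k/2$ be an integer. Since $g(x+iy)\ll y^{-k/2}$, the integral
$$P_{g,l}(z)=\int_0^\infty g(z+iy)\,y^{l-1}dy$$
is holomorphic for $\operatorname{Im}z>0$ and continuous for $\operatorname{Im}z\ge0$. Its $l$-th derivative is a non-zero multiple of $g$.

We claim that *$\operatorname{Re}P_{g,l}$ is not a polynomial on any real interval.* Otherwise, by Schwarz reflection, $P_{g,l}$ and hence $g$ would extend holomorphically across that interval. But $g(x+iy)\to0$ as $y\to 0$ for every rational $x$, so $g$ would be zero.

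If $j<k/2$, take $\gamma=\begin{pmatrix}a&*\\q&d\end{pmatrix}\in SL_2(\mathbb Z)$ with $0<-d<q$. The identity
$$\gamma\Big(-\frac dq+iy'\Big)=\frac aq+\frac{i}{q^2y'}\tag{2}$$
gives
$$P_{g,j}(a/q)=q^{k-2j}P_{h,k-j}(-d/q),\qquad h=i^k\,g|_k\gamma .$$
The form $h$ depends on $a$, but it belongs to a finite set, and it is non-zero if $g$ is.

Suppose now that $\Sigma_n=0$ for infinitely many $n$. If $j>k/2$, put $\beta_i=b_i$. If $j<k/2$, put $\beta_i=b_i^{-1}$ and replace $a$ by $-a^{-1}$ modulo $q$. In both cases we obtain finite sets $\mathcal F_i$ of continuous real functions on $[0,1]$ with two properties:

1. no element of $\mathcal F_1$ is a polynomial on an interval;
2. for these $n$, and for each $a$ in a fixed invertible class modulo $m$, there are $R_i\in\mathcal F_i$ with $\sum_iR_i(\langle\beta_ia/q\rangle)=0$, where $\langle\cdot\rangle$ is the fractional part.

The points $(\beta_ia/q)_i$ form a coset of a finite subgroup $Z_n$ of $(\mathbb R/\mathbb Z)^r$. Along a subsequence, these cosets converge in the Hausdorff metric to a coset of a closed subgroup $Z$.

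Let $i\geq2$. If a character $e(sx_1+tx_i)$ is trivial on $Z$, then it is close to 1 on the group $Z_n$, hence trivial on it. So $m(s+t\beta_i)\equiv0\pmod{p^n}$ for infinitely many $n$, which forces $s=t=0$. Therefore the Lie algebra $V\subset\mathbb R^r$ of $Z$ maps onto $\mathbb R^2$ under $x\mapsto(x_1,x_i)$. In the same way, it maps onto $\mathbb R$ under $x\mapsto x_1$, also when $r=1$.

Choose a point of the limit coset with no zero coordinate, and lift it to $x^*\in(0,1)^r$. By property 2 and continuity, a neighbourhood of $x^*$ in $x^*+V$ is covered by finitely many closed sets $\{\sum_iR_i(x_i)=0\}$. One of them has non-empty interior in $x^*+V$.

For $i\ge2$, choose $u_i\in V$ with first coordinate 1 and $i$-th coordinate 0. Take successive differences of the relation $\sum R_i(x_i)=0$ in the directions $hu_2,\dots,hu_r$. All terms but the first disappear. Hence, on some interval, the $(r-1)$-th difference of $R_1$ with step $h$ vanishes for all small $h$. Dividing by $h^{r-1}$, we see that $R_1^{(r-1)}=0$ there as a distribution. So $R_1$ is a polynomial on that interval, contrary to property 1. $\square$

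## 4 Proof of Proposition 4

Now $k$ is even and $j=k/2$. Identify $G=PSL_2(\mathbb R)$ with the unit tangent bundle of the upper half-plane, and give it a left-invariant Riemannian metric $d$. Write $v_s$ for the image of $v$ under the geodesic flow at time $s$. Let $v(x,y)$ be the downward unit vector at $x+iy$, so that $v(x,y)_s=v(x,ye^{-s})$.

Put $X=PSL_2(\mathbb Z)\backslash G$. Let $\Gamma\subset PSL_2(\mathbb Z)$ be the common stabilizer of the $g_i$. We write $\mu$ for the invariant probability measure on $X$ or on $\Gamma\backslash G$. We use three standard facts about these spaces.

- **(E)** The geodesic flow is ergodic.
- **(H)** Expanding horocycles equidistribute ([Kleinbock–Margulis 96], §2.2). If $\phi$ is bounded and continuous and $\omega$ is a compactly supported, bounded probability density, then
$$\int\omega(u)\,\phi(v(\xi+Yu,y))\,du\to\mu(\phi)\qquad\text{as } y/Y\to0,$$
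uniformly while $v(\xi,Y)$ stays in a compact subset of the quotient. In particular $\int_0^1\phi(v(x,y))\,dx\to\mu(\phi)$ as $y\to0$.
- **(C)** (Anosov's closing lemma.) There are $r_0,s_0>0$ with the following property. If $s\ge s_0$ and $d(v,v_s)\le r_0$ in $\Gamma\backslash G$, there is a periodic vector $v'$, with a period $s+O(1)$, such that $d(v_t,v'_t)\ll e^{-t}+e^{t-s}$ for $0\le t\le s$.

Let $g\in S_k(\Gamma)$. For the unit vector at $z$ with direction $\zeta\in\mathbb C$, $|\zeta|=\operatorname{Im}z$, put $\psi_g=\operatorname{Re}\big(g(z)(i\zeta)^{k/2}\big)$. This is a bounded Lipschitz function on $\Gamma\backslash G$. Averaging over $\zeta$ shows that $\mu(\psi_g)=0$. Moreover
$$\operatorname{Re}P_g(x)=\int_0^\infty\psi_g(v(x,y))\,\frac{dy}y .$$
As $g$ decays exponentially at the cusps, the integral of $|\psi_g|$ along a geodesic segment contained in a $PSL_2(\mathbb Z)$-translate of the horoball $\{\operatorname{Im}z\ge1\}$ is $O(1)$. For $x=a/q$ in lowest terms, this applies to the ranges $y\ge1$ and $y\le q^{-2}$. Applying it to $g$ and $ig$, we get, for any norm on $S_k(\Gamma)$,
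$$P_g(a/q)\ll\|g\|\log q .\tag{3}$$

The next lemma uses the argument of [Livšic 71]; for its application to cusp forms, see [Katok 85].

**Lemma 7** *The integral of $\psi_{g_1}$ over some closed geodesic of $\Gamma\backslash G$ is non-zero.*

**Proof** Write $\psi=\psi_{g_1}$, and suppose that all these integrals vanish. We first show that the integrals of $\psi$ over geodesic segments are uniformly bounded.

Let $\mathcal K\subset\Gamma\backslash G$ be the compact complement of the translates of $\{\operatorname{Im}z>2\}$. Cover it by closed sets $B_1,\dots,B_N$ of diameter at most $r_0$. Travel along a given segment as follows, stopping when its end is reached.

1. If the current point is outside $\mathcal K$, advance until the segment enters $\mathcal K$.
2. The current point lies in some $B_l$. Advance to the last visit of the segment to $B_l$.
3. Advance by one unit of time, and return to step 1.

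Each step contributes $O(1)$ to the integral. For step 1 this is the horoball bound. For step 2 it is trivial if the duration is at most $s_0$; otherwise it follows from (C), the Lipschitz property and our assumption. No $B_l$ is used twice, so the total is $O(N)$.

Hence the functions $x\mapsto\int_Y^\infty\psi(v(x,y))\,dy/y$ are bounded uniformly in $Y$. Write $g_1=\sum d_\nu e(\nu z)$. Parseval's formula gives, as $Y\to0$, that $\sum|d_\nu|^2\nu^{-k}<\infty$. On the other hand,
$$\frac{(k-1)!}{(4\pi)^k}\sum_\nu\frac{|d_\nu|^2}{\nu^{k}}=\int_0^\infty\Big(\int_0^1|g_1(x+iy)|^2y^k\,dx\Big)\frac{dy}y .$$
By (H), the inner integral has a positive limit as $y\to0$. So the right side is infinite, a contradiction. $\square$

Fix such a closed geodesic, and let $\kappa\ne0$ be the mean of $\psi_{g_1}$ on it. Let $\xi\in\mathbb R$ be the forward endpoint of one of its lifts. The vectors $v(\xi,y)$ are at distance $O(y)$ from this lift. They therefore stay in a compact subset of $\Gamma\backslash G$ for $y\le1$. Since also $d(v(x,y),v(\xi,y))\ll|x-\xi|/y$, we obtain
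$$\int_Y^\infty\psi_{g_1}(v(x,y))\,\frac{dy}y=\kappa\log\frac1Y+O(1)\qquad(|x-\xi|\le Y\le1).\tag{4}$$

Let $D$ be the largest degree of the $b_i$ over $\mathbb Q$, and put $\varepsilon_0=\min\big(\frac1{100},\frac1{12D}\big)$. Fix $0<\varepsilon\le\varepsilon_0$ and put $Y=q^{-\varepsilon}$. Choose a smooth probability density $\omega$ supported in $[-1,1]$, and set
$$W(x)=\frac1Y\sum_{l\in\mathbb Z}\omega\Big(\frac{x+l-\xi}Y\Big),\qquad \mathbb E\,F(a)=\frac mq\sum_{\substack{a\bmod q\\ a\equiv a_0\ (m)}}W(a/q)\,F(a).$$
The following lemma is proved in the appendix.

**Lemma 8** *We have $\mathbb E\,1\to1$. Let $\phi$ be bounded and continuous on $X$, and let $\rho>0$. Then, as $n\to\infty$,*
$$\mathbb E\,\phi\big(v(b_ia/q,y)\big)\to\mu(\phi),$$
*uniformly for $q^{-2+\rho}\le y\le q^{-\rho}$ if $i\ge2$, and uniformly for $q^{-2+\rho}\le y\le Yq^{-\rho}$ if $i=1$.*

This lemma concerns $X$ only. We make no assertion about equidistribution in $\Gamma\backslash G$.

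**Proof of the proposition** Let $\psi=\psi_{g_i}$. For $T\geq1$, define
$$\Phi_T(v)=\sum_{\gamma\in\Gamma\backslash PSL_2(\mathbb Z)}\Big|\frac1T\int_0^T\psi(\gamma v_s)\,ds\Big| .$$
Because we have summed over the sheets, this is a bounded continuous function on $X$. By (E) and the mean ergodic theorem, $\mu(\Phi_T)\to0$ as $T\to\infty$. Comparing an integral with the average of its time translates gives, for all $x$ and all $y_1<y_2$,
$$\Big|\int_{y_1}^{y_2}\psi(v(x,y))\frac{dy}y\Big|\le\int_{y_1}^{y_2}\Phi_T(v(x,y))\frac{dy}y+T\|\psi\|_\infty .$$

Let $i\ge2$. Apply this inequality on $[q^{-2+\rho},q^{-\rho}]$. The remaining values of $y$ contribute at most $2\rho\|\psi\|_\infty\log q+O(1)$. By Lemma 8,
$$\limsup_{n\to\infty}\frac{\mathbb E\,|\operatorname{Re}P_{g_i}(b_ia/q)|}{\log q}\le2\mu(\Phi_T)+2\rho\|\psi\|_\infty .$$
Letting $T\to\infty$ and $\rho\to0$, we see that the left side is zero. For $i=1$, the same argument on $[q^{-2+\rho},Yq^{-\rho}]$ gives
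$$\mathbb E\,\Big|\int_0^Y\psi_{g_1}(v(a/q,y))\frac{dy}y\Big|=o(\log q).$$
Finally, (4) applies, modulo 1, to every $a/q$ in the support of $W$. Hence
$$\mathbb E\,\big|\Sigma_n(a)-\kappa\varepsilon\log q\big|=o(\log q).$$
Since the weights are non-negative and $\mathbb E\,1\to1$, suitable integers $a_n$ exist. $\square$

## 5 Appendix: proof of the equidistribution lemma

When $a$ runs over all units modulo $q$, the equidistribution of the geodesics ending at $a/q$ is known; see [Heilbronn 69] and [David–Shapira 18], and [Marklof–Strömbergsson 03] for discrete points on a horocycle. Lemma 8 requires a version in which $a$ is confined to an interval of length about $q^{1-\varepsilon}$ and then multiplied by $b_i$.

Let $\tau$ be the divisor function and $S(h,l;c)$ the Kloosterman sum. We use the Weil–Estermann bound ([Iwaniec–Kowalski 04], Corollary 11.12):
$$|S(h,l;c)|\le\tau(c)\,(h,l,c)^{1/2}c^{1/2}.\tag{5}$$

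**Fourier coefficients.** The Fourier coefficients of $W$ satisfy $\widehat W(0)=1$ and $\widehat W(t)\ll_B(1+|t|Y)^{-B}$ for every $B$. In particular $\sum_t|\widehat W(t)|\ll q^\varepsilon$. For an integer $h$ and a unit $b$,
$$\mathbb E\,e(hba/q)=\sum_{t\equiv-bh\ (q/m)}\widehat W(t)\,e\big((t+bh)a_0/q\big).\tag{6}$$
Taking $h=0$ gives $\mathbb E\,1\to1$. As $\mu$ is a probability measure, it now suffices to prove the lemma for $\phi\in C_c^\infty(X)$.

Put $\widehat\phi(h,y)=\int_0^1\phi(v(x,y))e(-hx)\,dx$. By (H), $\widehat\phi(0,y)\to\mu(\phi)$ as $y\to0$. Integration by parts gives
$$\widehat\phi(h,y)\ll_B(1+|h|y)^{-B}.\tag{7}$$
We also need the estimate
$$\widehat\phi(h,y)\ll y^{1/5}\qquad(h\ne0,\ y\le1).\tag{8}$$
Here is the standard proof. Let $\Gamma_\infty$ be the group of integer translations, and write $\phi(v)=\sum_{\gamma\in\Gamma_\infty\backslash PSL_2(\mathbb Z)}\Psi(\gamma v)$ with $\Psi\in C_c^\infty(\Gamma_\infty\backslash G)$. Suppose that $\Psi$ is supported where $\operatorname{Im}z\ge1/A$. We may assume $y<1/A$, so that the identity coset contributes nothing.

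Expand $\Psi=\sum_l\Psi_l(\operatorname{Im}z,\theta)\,e(l\operatorname{Re}z)$, where $\theta$ is the direction of the vector; then $\sum_l\|\Psi_l\|_\infty<\infty$. If $\gamma=\begin{pmatrix}a&*\\c&d\end{pmatrix}$ with $c\geq1$, and $u=x+d/c$, then
$$\gamma(x+iy)=\frac ac-\frac1{c^2(u+iy)},$$
and the direction of $\gamma v(x,y)$ depends only on $u+iy$. Unfolding therefore gives
$$\widehat\phi(h,y)=\sum_{c\ge1}\sum_l S(h,l;c)\,I(c,l),$$
where $I(c,l)$ is an integral in $u$ whose integrand is bounded by $\|\Psi_l\|_\infty$ and supported where $c^2(u^2+y^2)\le Ay$. By (5),
$$\widehat\phi(h,y)\ll y^{1/2}\sum_{c\le\sqrt{A/y}}\tau(c)\,(h,c)^{1/2}c^{-1/2}\ll\tau(|h|)\,y^{1/4-1/100}.$$
This proves (8) for $|h|\le y^{-2}$, and (7) covers larger $h$.

Write $b=b_i$. We distinguish three ranges of $y$. In the first two we use the following consequence of (6):
$$\mathbb E\,\phi(v(ba/q,y))=\sum_{t+bh\equiv0\ (q/m)}\widehat W(t)\,\widehat\phi(h,y)\,e\big((t+bh)a_0/q\big).\tag{9}$$

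**First range: $y\ge q^{-10\varepsilon}$.** By rapid decay we may restrict (9) to $|t|,|h|\le q^{11\varepsilon}$, with an error $o(1)$.

Let $i\ge2$, and let $Q\in\mathbb Z[x_1,x_2]$ be the homogenized minimal polynomial of $b$. The congruence in (9) implies that $q/m$ divides $Q(-t,h)$. This integer is $O(q^{11D\varepsilon})=O(q^{11/12})$, so it is zero for large $n$. As $b$ is irrational, $t=h=0$. Thus (9) equals $\widehat\phi(0,y)+o(1)$, which tends to $\mu(\phi)$ because $y\le q^{-\rho}$.

If $i=1$, the congruence forces $t=-h$. Then (9) equals $\int_0^1W(x)\phi(v(x,y))\,dx+o(1)$. This tends to $\mu(\phi)$ by (H), because $y/Y\le q^{-\rho}$ and $v(\xi,Y)$ stays in a compact set.

**Second range: $q^{-9/8}\le y\le q^{-10\varepsilon}$.** The terms of (9) with $h=0$ give $\mu(\phi)+o(1)$. By (7), the other terms may be restricted to $|h|\le q^\varepsilon/y$. For each $t$, the integer $h$ lies in one class modulo $q/m$. By (8), these terms contribute
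$$\ll q^\varepsilon\,y^{1/5}\Big(1+\frac{q^\varepsilon}{qy}\Big)\ll q^{-\varepsilon}+q^{2\varepsilon-1/10}=o(1).$$

**Third range: $q^{-2+\rho}\le y\le q^{-9/8}$.** Put $y'=1/(q^2y)$, so that $q^{-7/8}\le y'\le q^{-\rho}$. Let $\phi^*$ be $\phi$ composed with reversal of the tangent vector; it has the same integral as $\phi$. By (2),
$$\phi(v(ba/q,y))=\phi^*\big(v(-\overline{ba}/q,\,y')\big),$$
where the bar denotes inversion modulo $q$. This is the step that requires invariance under the whole modular group. Consequently
$$\mathbb E\,\phi(v(ba/q,y))=\sum_h\widehat{\phi^*}(h,y')\;\mathbb E\,e\big(-h\,\overline{ba}/q\big).$$
The term $h=0$ tends to $\mu(\phi)$.

For $h\ne0$, we separate $a$ from its inverse by means of Kloosterman sums modulo $p^n$, as in [Parent 96], Lemme 7. Expanding $W$ and the condition $a\equiv a_0\pmod m$ in additive characters, and applying (5), we find
$$\big|\mathbb E\,e(-h\,\overline{ba}/q)\big|\le\frac1q\sum_t|\widehat W(t)|\sum_{s\bmod m}\big|S(t+sq/m,-h\bar b;q)\big|\ll q^{\varepsilon-1/2}\,\tau(q)\,(h,q)^{1/2}.$$
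By (7), only $|h|\le H=q^{7/8+\varepsilon}$ matters. We have $\sum_h|\widehat{\phi^*}(h,y')|^2\le\|\phi\|_\infty^2$ and $\sum_{0<|h|\le H}(h,q)\le2H\tau(q)$. By the Cauchy–Schwarz inequality, the terms with $0<|h|\le H$ contribute
$$\ll q^{\varepsilon-1/2}\,\tau(q)^{3/2}H^{1/2}=\tau(q)^{3/2}\,q^{3\varepsilon/2-1/16}=o(1).$$
All the estimates are uniform in $y$, and the lemma follows. $\square$
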